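\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{A quasi-polynomial-time approximation scheme for minimum-weight directed feedback vertex set in planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give the first approximation scheme for the directed feedback vertex set problem in planar digraphs. For arbitrary nonnegative vertex weights and any $\epsilon>0$, it finds a $(1+\epsilon)$-approximate solution in deterministic time $n^{O(\epsilon^{-1}\log^4 n)}$. The best earlier ratio was $12/5$, in polynomial time. It follows that the problem is not APX-hard unless NP has quasi-polynomial-time algorithms.
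\end{abstract}

\section{Introduction}

Given a digraph $G$ with $n$ vertices and nonnegative vertex weights, the \emph{directed feedback vertex set problem} (DFVS) asks for a vertex set $S$ of minimum weight such that $G-S$ has no directed cycle.
In general digraphs the best known ratio is $O(\log n\log\log n)$, due to Seymour~\cite{Sey95} and Even, Naor, Schieber and Sudan~\cite{ENSS98}.
No constant ratio is possible under the Unique Games Conjecture (see~\cite{Sve13}), and a recent preprint~\cite{OAI26} obtains the same conclusion from $\mathrm{P}\ne\mathrm{NP}$.

DFVS remains NP-hard in planar digraphs, where it contains planar vertex cover (see~\cite{BCX26}).
Goemans and Williamson~\cite{GW98} give a constant-factor approximation for this case by the primal-dual method.
The best ratio is the $12/5$ of Berman and Yaroslavtsev~\cite{BY12}, and Sun~\cite{Sun24} obtains a constant ratio for bounded genus.
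Recent progress on planar DFVS has been on the parameterized side: Sheng and Xiao~\cite{SX26} give a polynomial kernel, and Lokshtanov, Saurabh and Xue~\cite{LSX26} give single-exponential algorithms.

The two closest relatives of planar DFVS are much better understood.
If arcs are deleted instead of vertices, the problem can be solved exactly in polynomial time, based on the theorem of Lucchesi and Younger~\cite{LY78}.
If the graph is undirected, there is a polynomial-time approximation scheme (PTAS), both without weights~\cite{KK01,DH05} and with weights~\cite{CCKMM16}.
For planar DFVS itself, to our knowledge, it has been open whether the ratio can be brought arbitrarily close to $1$ or the problem is APX-hard, even for unit weights.
We answer this question up to quasi-polynomial time.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $\epsilon\in(0,1)$ and an $n$-vertex planar digraph with nonnegative vertex weights, returns a directed feedback vertex set of weight at most $1+\epsilon$ times the minimum. Its running time is $n^{O(\epsilon^{-1}\log^4 n)}$, plus a polynomial in the input length.
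\end{theorem}

\begin{corollary}
Planar DFVS is not APX-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log^4 n)})$.
\end{corollary}

Our algorithm is a \emph{quasi-polynomial-time approximation scheme} (QPTAS).
We do not obtain a PTAS, and whether one exists remains open.

We assume that $G$ is connected and that no arc is repeated, so $G$ has $O(n)$ arcs and faces.
We also assume $\epsilon\ge 1/n$, since otherwise exhaustive search meets the time bound.

\subsection{The approach}

Our scheme shares its broad outline with the PTAS of Zheng~\cite{Zheng17} for planar three-edge connected and three-vertex connected spanning subgraphs.
It builds on work of Baker~\cite{Baker94} and Klein~\cite{Klein08}, and Neuwohner, Traub and Zenklusen~\cite{NTZ25} have since handled higher connectivity.
Zheng picks a boundary by averaging over many nearly disjoint candidates, buys it, and shares it between the adjacent slices.
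Everything outside a slice is replaced by contracted nodes.
Each slice is then an instance of the same global connectivity problem, an optimal solution restricts to a solution of each slice, and arbitrary solutions of the slices can be combined.

Planar DFVS is also a connectivity problem, in the dual.
Deleting a vertex of $G$ amounts to buying a face of the dual digraph $D$, which joins all the vertices on that face, and the goal is to make $D$ strongly connected.
There are two obstacles.
First, the weight of a layer of $G$ is unrelated to the optimum, so we cannot afford a whole boundary.
Second, reachability has a direction, so the solutions of two slices may each rely on the other.
We deal with them in the following steps.

\begin{description}
\item[Shifting Step.] List many balanced splits of $D$ in which all arcs between the two sides point the same way. Each split comes with a cheap set of faces that must be bought. By averaging, some split on the list cuts only polylogarithmically many faces of the optimal solution.
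\item[Slicing Step.] Guess these faces, buy them, and contract them into \emph{portals} that belong to both slices.
\item[Recursion Step.] Solve the upstream slice against a small guessed summary of the downstream slice. Then solve the downstream slice against the solution actually found upstream.
\item[Combining Step.] Return the two solutions together with the faces bought.
\end{description}

The boundaries in the first step are closed directed walks of $G$, which take the place of Baker's layers.
Such a walk may be long, and paths in $D$ may cross it for free, but only in one direction.
So a path between two consecutive portals crosses it at most once.
This is why a small summary is enough.

The first step rests on the following theorem.
Its terms are defined in Section~\ref{sec:prelim}, and it is proved in Section~\ref{sec:split}.

\begin{theorem}\label{thm:split}
Let $(D,\F,w)$ be a priced plane digraph with at most $n$ faces and $\F\neq\emptyset$. Let $B\ge1$ be an integer and $\delta\in(0,1)$. In time polynomial in $n$, $B$ and the input length, we can compute a list of splits, each of price at most $\delta B$, with the following property. For every $O\subseteq\F$ with $w(O)\le B$, some split on the list cuts at most
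\[
c=1+54\lceil\log_2(n+1)\rceil/\delta
\]
faces of $O$.
\end{theorem}

Several ingredients come from earlier work.
Recursing on separators that become small after a cheap contraction goes back to the schemes for planar TSP~\cite{GKP95,AGKKW98}, and was used for other undirected problems in~\cite{BCGZ05,CCKMM16}.
Separators made of directed paths are due to Thorup~\cite{Tho04}, and Friggstad and Mousavi~\cite{FM23} apply them to directed Steiner tree.
The proof of Theorem~\ref{thm:split} combines region growing~\cite{GVY96,Sey95,ENSS98}, the fundamental cycles of Lipton and Tarjan~\cite{LT79}, and multiplicative weights in the style of Garg and K\"onemann~\cite{GK07}.

\section{Preliminaries}\label{sec:prelim}

Digraphs may have loops and parallel arcs.
Paths and walks are directed, while \emph{connected} and \emph{component} refer to the underlying undirected graph.
A \emph{plane} digraph is one drawn on the sphere without crossings.
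Two connected plane digraphs $G$ and $D$ are \emph{dual} if their underlying graphs are dual and each arc of $G$ crosses its partner in $D$ from left to right.
We identify the vertices of each with the faces of the other.
The following two facts are standard.

\begin{observation}\label{obs:cut}
If all arcs of $D$ between a vertex set $U$ and its complement point into $U$, then their partners form a union of directed cycles of $G$.
\end{observation}

\begin{observation}\label{obs:wind}
For every closed walk $W$ in $G$ there is an integer function $h$ on $V(D)$, the \emph{winding number}, that increases along each arc of $D$ by the number of times $W$ uses its partner.
\end{observation}

For a set $S$ of faces of $D$, let $D+S$ be obtained from $D$ by adding arcs in both directions between any two vertices that lie on the boundary of a common face in $S$.

\begin{lemma}\label{lem:dual}
Let $G$ and $D$ be dual and let $S\subseteq V(G)$. An arc of $G$ lies on no directed cycle of $G-S$ if and only if both ends of its partner lie in the same strong component of $D+S$. In particular, $G-S$ is acyclic if and only if $D+S$ is strongly connected.
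\end{lemma}
\begin{proof}
Let $e$ be an arc of $G$ with partner $(u,v)$.
Suppose $e$ lies on a directed cycle of $G-S$.
The winding number of this cycle is constant on the boundary of each face in $S$, so it never decreases along an arc of $D+S$.
It is larger at $v$ than at $u$, so $v$ does not reach $u$.

Conversely, suppose the set $U$ of vertices reachable from $v$ in $D+S$ does not contain $u$.
No arc leaves $U$, and no face in $S$ has vertices both inside and outside $U$.
So the cycles given by Observation~\ref{obs:cut} avoid $S$, and one of them contains $e$.
\end{proof}

A \emph{priced plane digraph} $(D,\F,w)$ consists of a plane digraph $D$, not necessarily connected, a set $\F$ of faces of $D$ that are open disks, and a positive integer weight $w(f)$ for each $f\in\F$.
Only faces in $\F$ can be bought.
The boundary of each of them is connected.

\begin{definition}
Let $N=|V(D)|$. A \emph{split} consists of a set $X\subseteq\F$ and a partition of $V(D)$ into possibly empty sets $Y,P_1,P_2$ such that
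\begin{enumerate}
\item[(S1)] $Y$ is empty, or it induces a connected subgraph of $D$ and lies in one strong component of $D+X$;
\item[(S2)] no arc of $D$ goes from $P_2$ to $P_1$;
\item[(S3)] $|P_1|,|P_2|\le 11N/12$.
\end{enumerate}
Its \emph{price} is $w(X)$. It \emph{cuts} a face in $\F$ if the boundary of that face meets both $P_1$ and $P_2$.
\end{definition}

The recursion works with the following generalization of strong connectivity.

\begin{definition}
An \emph{instance} $I$ consists of
\begin{itemize}
\item a priced plane digraph $(D,\F,w)$;
\item additional vertices $b_0,\dots,b_i$, called \emph{anchors};
\item a set $Z$ of \emph{portals}, consisting of the anchors and some vertices of $D$;
\item a set $J$ of additional arcs, each with at least one end in $Z$, that includes $(b_{j},b_{j+1})$ for $0\le j<i$;
\item a \emph{rank} $t(v)\in\{0,\dots,i\}$ for every vertex, with $t(b_j)=j$, and $t(v)=i$ for all $v\notin Z$.
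\end{itemize}
For $S\subseteq\F$, let $I[S]$ be $D+S$ together with the anchors and $J$. The set $S$ is \emph{feasible} if, in $I[S]$, every vertex $v$ is reachable from $b_0$ and reaches $b_{t(v)}$.
\end{definition}

The anchors and the arcs of $J$ are not part of the drawing.
Anchors stand for parts of the graph outside the current slice.
Ranks record which of those parts a vertex may rely on, and they prevent circular dependencies.

\section{QPTAS for DFVS}\label{sec:alg}

This section derives Theorem~\ref{thm:main} from Theorem~\ref{thm:split}.
Fix an instance $I$, a split $(X,Y,P_1,P_2)$ of its priced plane digraph, and a set $Q$ of faces cut by the split.

We first build the \emph{contracted instance} $I'$.
Take the set $Y$, if it is nonempty, and the vertex sets of the boundaries of the faces in $Q$, and merge sets that intersect.
Each resulting set induces a connected subgraph of $D$ and lies in one strong component of $D+(X\cup Q)$.
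Contract a spanning tree of each set, keeping all loops and parallel arcs.
The new vertex becomes a portal.
It inherits the arcs of $J$ at the set, and its rank is the minimum rank in the set.
These contractions preserve the faces of the drawing.
Finally, remove from $\F$ all faces cut by the split.

\begin{lemma}\label{lem:contract}
If $S$ is feasible for $I'$, then $S\cup X\cup Q$ is feasible for $I$. If $O$ is feasible for $I$ and $Q$ is the set of faces of $O$ cut by the split, then $O\setminus Q$ is feasible for $I'$.
\end{lemma}
\begin{proof}
Each contracted set lies in one strong component of $D+(X\cup Q)$, so paths of $I'[S]$ lift to walks of $I[S\cup X\cup Q]$.
Thus every vertex $v$ is reachable from $b_0$ and reaches some $b_j$ with $j\le t(v)$.
It then reaches $b_{t(v)}$ along the anchors.

Conversely, paths of $I[O]$ map to walks of $I'[O\setminus Q]$.
A contracted vertex reaches its anchor because a member of minimum rank does.
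\end{proof}

From now on $D'$, $Z$ and $b_0,\dots,b_i$ denote the plane digraph, the portals and the anchors of $I'$.
For $j=1,2$, let $V_j$ be the set of non-portal vertices of $I'$ that come from $P_j$.
So $Z,V_1,V_2$ partition the vertices of $I'$.
Among the faces that can be bought in $I'$, let $\F_1$ consist of those with no vertex in $V_2$, and let $\F_2$ consist of the others.
The cut faces have been removed and every arc of $J$ has an end in $Z$, so we have the following.

\begin{observation}\label{obs:oneway}
No face in $\F_2$ has a vertex in $V_1$. For every $S\subseteq\F_1\cup\F_2$, the digraph $I'[S]$ has no arc from $V_2$ to $V_1$, and all its arcs from $V_1$ to $V_2$ belong to $D'$.
\end{observation}

An \emph{exit} is a vertex of $V_1$ with an arc to $V_2$.
A \emph{promise} is an arc from an exit or a portal to a portal.
We define two instances, called \emph{slices}.

\begin{description}
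\item[First slice.] For a set $\Gamma$ of promises, $I_1(\Gamma)$ is obtained from $I'$ by deleting $V_2$ and allowing only the faces in $\F_1$. We add a new anchor $b_{i+1}$ and give the vertices of $V_1$ rank $i+1$. We add to $J$ the arcs of $\Gamma$, and arcs to $b_{i+1}$ from $b_i$ and from every exit.
\item[Second slice.] For $S_1\subseteq\F_1$, $I_2(S_1)$ is obtained from $I'$ by deleting $V_1$ and allowing only the faces in $\F_2$. For $z\in Z$ and $v\in Z\cup V_2$, we add the arc $(z,v)$ to $J$ if $I'[S_1]$ has a path from $z$ to $v$ whose internal vertices all lie in $V_1$. We call these arcs \emph{shortcuts}.
\end{description}

A face in $\F_j$ keeps its entire boundary in the $j$th slice, so it is still a face and still an open disk.
Hence both slices are instances.

\begin{observation}\label{obs:entry}
If $S_1$ is feasible for $I_1(\Gamma)$, then every $u\in V_1$ is the end of a path of $I'[S_1]$ that starts in $Z$ and has all other vertices in $V_1$.
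\end{observation}

Indeed, take a path from $b_0$ to $u$ in $I_1(\Gamma)[S_1]$ and keep the part from its last portal on.
That portal is not $b_{i+1}$, which has no outgoing arc.
The arcs added in the first slice all end at portals, so this part uses none of them.

The next lemma says that a solution of $I'$ pays for both slices, however the first one is solved.

\begin{lemma}\label{lem:restrict}
Let $O$ be feasible for $I'$ and let $O_j=O\cap\F_j$. There is a set $\Gamma$ of at most $2|Z|$ promises such that
\begin{enumerate}
\item[(a)] $O_1$ is feasible for $I_1(\Gamma)$, and
\item[(b)] for every $S_1$ that is feasible for $I_1(\Gamma)$, the set $O_2$ is feasible for $I_2(S_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{segment} is a path of $I'[O]$ between two distinct portals that has no internal portal.
Let $A$ be the digraph on $Z$ with an arc $(z,z')$ whenever there is a segment from $z$ to $z'$.
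Reachability among portals is the same in $A$ and in $I'[O]$.

We select at most $2|Z|$ arcs of $A$.
First select a spanning out-tree rooted at $b_0$.
Next, for each portal $z$, let $j(z)\le t(z)$ be the least $j$ such that $z$ reaches $b_j$.
If $z\ne b_{j(z)}$, select the first arc $(z,z')$ of a shortest path in $A$ from $z$ to $b_{j(z)}$.
Then $j(z')=j(z)$, and $z'$ is closer to this anchor.
So the selected arcs lead from $b_0$ to every portal $z$, and from $z$ to $b_{j(z)}$.

Fix a segment for each selected arc $(z,z')$.
By Observation~\ref{obs:oneway}, its vertices in $V_1$ precede its vertices in $V_2$.
If it is a path of $I'[O_1]-V_2$, we do nothing.
Otherwise there are two cases.
\begin{description}
\item[Case 1: the segment avoids $V_1$.]
If it meets $V_2$, each of its arcs has an end in $V_2$ and so does not come from a face in $O_1$.
If it does not meet $V_2$, it is a single arc, which must come from a face in $O_2$.
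Either way it is a path of $I'[O_2]-V_1$.
We put $(z,z')$ in $\Gamma$.
\item[Case 2: the segment meets $V_1$.]
An arc with an end in $V_1$ does not come from a face in $O_2$, so the segment meets $V_2$ as well.
It consists of a path of $I'[O_1]-V_2$ from $z$ to an exit $u$, an arc $(u,v)$ of $D'$ with $v\in V_2$, and a path of $I'[O_2]-V_1$ from $v$ to $z'$.
We put $(u,z')$ in $\Gamma$.
\end{description}

We prove (a).
Every selected arc is realized by a path of $I_1(\Gamma)[O_1]$.
Using also the arcs between consecutive anchors, every portal is reachable from $b_0$, and reaches both its own anchor and $b_{i+1}$.
Now let $u\in V_1$.
A path from $b_0$ to $u$ in $I'[O]$ stays in $V_1$ after its last portal, so $u$ is reachable in $I_1(\Gamma)[O_1]$.
A path from $u$ to $b_i$ in $I'[O]$ meets an exit or a portal before it meets $V_2$, so $u$ reaches $b_{i+1}$ in $I_1(\Gamma)[O_1]$.

We prove (b).
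Write $M=I_2(S_1)[O_2]$.
Consider a path of $I_1(\Gamma)[S_1]$ from $z\in Z$ to $z'\in Z$ with all internal vertices in $V_1$.
We claim that $z$ reaches $z'$ in $M$.
If the path uses no promise, then $(z,z')$ is a shortcut.
Otherwise its last arc is its only promise.
If this promise comes from Case~1, it is $(z,z')$, and its segment is a path of $M$.
If it is a promise $(u,z')$ from Case~2, let $(u,v)$ be the arc of $D'$ on its segment.
Then $(z,v)$ is a shortcut, and the rest of the segment leads from $v$ to $z'$ in $M$.
This proves the claim.
Since $S_1$ is feasible and $b_{i+1}$ has no outgoing arc, it follows that in $M$ every portal is reachable from $b_0$ and reaches its anchor.

Finally let $v\in V_2$.
A path from $v$ to $b_i$ in $I'[O]$ stays in $V_2$ until its first portal, so $v$ reaches a portal, and hence $b_i$, in $M$.
On a path from $b_0$ to $v$ in $I'[O]$, let $(u,v')$ be the last arc that enters $V_2$.
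The part from $v'$ to $v$ lies in $M$.
If $u$ is a portal, then $(u,v')$ is an arc of $M$.
If $u\in V_1$, then Observations~\ref{obs:oneway} and~\ref{obs:entry} give a shortcut from some portal to $v'$.
In both cases $v$ is reachable from $b_0$ in $M$.
\end{proof}

Solutions of the slices can be combined even if the promises were guessed wrongly.

\begin{lemma}\label{lem:combine}
Let $\Gamma$ be any set of promises. If $S_1$ is feasible for $I_1(\Gamma)$ and $S_2$ is feasible for $I_2(S_1)$, then $S_1\cup S_2$ is feasible for $I'$.
\end{lemma}
\begin{proof}
Every arc of $I_2(S_1)[S_2]$ is realized by a path of $I'[S_1\cup S_2]$.
So in $I'[S_1\cup S_2]$ every vertex of $Z\cup V_2$ is reachable from $b_0$, and reaches its anchor and hence $b_i$.

Let $u\in V_1$.
It is reachable from a portal by Observation~\ref{obs:entry}.
Take a path from $u$ to $b_{i+1}$ in $I_1(\Gamma)[S_1]$ and stop at the first vertex that is an exit or lies in $Z$.
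Up to that point the path uses only arcs of $I'[S_1]$.
So $u$ reaches $Z\cup V_2$, and therefore $b_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We describe the algorithm, then bound the weight of its output, and then bound its running time.

If the vertices of weight zero form a feedback vertex set, we return them.
Otherwise we try each positive vertex weight as the largest weight $w^*$ in an optimal solution.
Let $\F$ be the set of vertices of weight at most $w^*$.
Replace each such weight $w(v)$ by $\lfloor w(v)/\mu\rfloor+1$, where $\mu=\epsilon w^*/n$.
In units of $\mu$, this raises the weight of any set by at most $n$, so it loses a factor of at most $1+\epsilon$.
The new weights are positive integers bounded by $n^2+1$.

Let $D$ be the dual of $G$.
The initial instance has a single portal, the anchor $b_0$, which is joined in both directions to one vertex of $D$.
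By Lemma~\ref{lem:dual}, its feasible sets are exactly the feedback vertex sets contained in $\F$.
Put
\[
d=1+\lceil\log_{24/23}|V(D)|\rceil,\qquad \delta=\frac{\epsilon}{2d},\qquad p=1+d(c+2),
\]
with $c$ as in Theorem~\ref{thm:split}.
These values stay fixed.
An instance $I$ whose plane digraph has $N$ vertices is solved as follows.
\begin{enumerate}
\item If $\emptyset$ is feasible, return it. If $\F$ is infeasible, report failure.
\item If $N\le 24p$, return the lightest feasible set of at most $N$ faces.
\item Otherwise try every $B\in\{1,\dots,w(\F)\}$, every split on the list of Theorem~\ref{thm:split}, every set $Q$ of at most $c$ cut faces, and every set $\Gamma$ of at most $2p$ promises. Recursively compute a solution $S_1$ of $I_1(\Gamma)$, and then a solution $S_2$ of $I_2(S_1)$. Over all choices for which both calls succeed, return the lightest set $X\cup Q\cup S_1\cup S_2$.
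\end{enumerate}

A slice has at most $c+2$ more portals than $I$, namely at most $c+1$ contracted vertices and one anchor.
If a slice has at most $p$ portals and $N>24p$, then its plane digraph has at most $11N/12+p\le 23N/24$ vertices.
By induction, the recursion has depth at most $d$ and every instance has at most $p$ portals.
Contractions and deletions do not increase the number of faces, so Theorem~\ref{thm:split} always applies with the original $n$.

By Lemmas~\ref{lem:contract} and~\ref{lem:combine}, every returned set is feasible.
We show by induction on $k$ that, on a feasible instance at depth $d-k$, the algorithm returns a set of weight at most $(1+\delta)^k$ times the optimum.

Step~1 is exact.
So is Step~2.
To see this, add the faces of a minimal feasible set one at a time, merging the vertices on each boundary into one class.
Reachability depends only on the final classes, so each face must merge at least two classes.
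Hence there are fewer than $N$ faces.

In Step~3, let $O$ be optimal.
Consider $B=w(O)$, a split that cuts at most $c$ faces of $O$, and the set $Q$ of those faces.
Then $O\setminus Q$ is feasible for $I'$ by Lemma~\ref{lem:contract}.
Apply Lemma~\ref{lem:restrict} to it to get $\Gamma$, $O_1$ and $O_2$.
For this choice both calls succeed, and
\[
\begin{array}{rll}
w(X\cup Q\cup S_1\cup S_2)
 &\le \delta\, w(O)+w(Q)+w(S_1)+w(S_2) &\text{by Theorem~\ref{thm:split}}\\
 &\le \delta\, w(O)+w(Q)+(1+\delta)^{k-1}\bigl(w(O_1)+w(O_2)\bigr) &\text{by Lemma~\ref{lem:restrict} and induction}\\
 &\le (1+\delta)^{k}\,w(O) &\text{as $Q,O_1,O_2$ partition $O$.}
\end{array}
\]
Since $(1+\delta)^d\le e^{\epsilon/2}\le1+\epsilon$, the overall ratio is at most $(1+\epsilon)^2\le 1+3\epsilon$.
Running the algorithm with $\epsilon/3$ gives the stated ratio.

For the running time, we have $d=O(\log n)$, $c=O(\epsilon^{-1}\log^2n)$ and $p=O(\epsilon^{-1}\log^3 n)$.
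Each call takes $n^{O(p)}$ time of its own and makes $n^{O(p)}$ recursive calls.
The total is $n^{O(pd)}=n^{O(\epsilon^{-1}\log^4n)}$.
\end{proof}

\section{Balanced splits of plane digraphs}\label{sec:split}

It remains to prove Theorem~\ref{thm:split}.
We first find one split whose cut faces are short under a given length function, and then vary the lengths.

Let $N=|V(D)|$ and $\lambda=\lceil\log_2(n+1)\rceil$.
Let $D_0$ be a component of $D$ with the most vertices, and let $N_0=|V(D_0)|$.
In this section $G$ denotes the dual of $D_0$.
It has at most $n$ vertices and exactly $N_0$ faces.
Every face in $\F$ whose boundary lies in $D_0$ is a vertex of $G$.

Fix $\Delta>0$ and positive lengths $\ell(f)$ for $f\in\F$, and put $L=\sum_{f\in\F}w(f)\ell(f)$.
Vertices of $G$ outside $\F$ have length zero and contribute zero to all sums below.
The length of a path in $G$ is the total length of its vertices, including both ends.

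A subgraph $K$ of $G$ is \emph{central} if it is strongly connected and each face of $K$ contains fewer than $N_0/2$ faces of $G$.
A strongly connected subgraph that contains a central one is central.

\begin{observation}\label{obs:central}
Any two central subgraphs share a vertex.
\end{observation}

Indeed, if they were disjoint, each would lie in a face of the other.
These two faces would together contain all $N_0$ faces of $G$.

\begin{lemma}\label{lem:grow}
In polynomial time we can find $X\subseteq\F\cap V(G)$ with $w(X)\le 9\lambda L/\Delta$ such that the following holds. If $G-X$ has a central strong component $K$, then every vertex of $K$ reaches every vertex of $K$ by a path in $K$ of length at most $\Delta$.
\end{lemma}
\begin{proof}
Start with $X$ equal to the set of vertices of length more than $\Delta/3$.
It has weight at most $3L/\Delta$.

Suppose $G-X$ has a central strong component $K$, which is unique by Observation~\ref{obs:central}.
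Suppose also that $K$ has vertices $u$ and $v$ such that every path from $u$ to $v$ in $K$ is longer than $\Delta$.
For $x\in V(K)$, let $a(x)$ be the minimum length of a path from $u$ to $x$ in $K$, not counting $\ell(x)$.
Define $a'(x)$ in the same way using paths from $x$ to $v$.
We have $a(x)+\ell(x)+a'(x)>\Delta$, so the sets $\{x:a(x)<\Delta/3\}$ and $\{x:a'(x)<\Delta/3\}$ are disjoint.
By Observation~\ref{obs:central}, one of them contains no central subgraph.
We can tell which by computing strong components.
Assume it is the first, since the other case follows by reversing all arcs.

For $0<\rho\le\Delta/3$ define
\[
A_\rho=\{x:a(x)<\rho\},\qquad X_\rho=\{x:a(x)<\rho\le a(x)+\ell(x)\}.
\]
The vertices of $X_\rho$ have positive length, so they lie in $\F$.
Every arc of $K$ that leaves $A_\rho$ starts in $X_\rho$.
Consider the piecewise linear function
\[
g(\rho)=\frac Ln+\sum_{x\in A_\rho}w(x)\min\{\ell(x),\rho-a(x)\}.
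\]
It starts at $L/n$, never exceeds $(n+1)L/n$, and has left derivative $w(X_\rho)$.
Since $e^\lambda\ge n+1$, this derivative cannot exceed $(3\lambda/\Delta)g(\rho)$ on the whole interval.
So some $\rho$ satisfies
\begin{equation}\label{eq:grow}
w(X_\rho)\le\frac{3\lambda}{\Delta}\Bigl(\frac Ln+\sum_{x\in A_\rho}w(x)\ell(x)\Bigr).
\end{equation}
We find it among the $O(n)$ distinct pairs $(A_\rho,X_\rho)$, add $X_\rho$ to $X$, and repeat.

Each strong component of $K-X_\rho$ is contained in $A_\rho$ or disjoint from it, and those contained in it are not central.
So the next central component, if there is one, lies in $K-A_\rho$.
The sets $A_\rho$ of different rounds are therefore disjoint.
They are nonempty, so there are at most $n$ rounds.
Summing~(\ref{eq:grow}) gives $w(X)\le 3L/\Delta+6\lambda L/\Delta\le9\lambda L/\Delta$.
\end{proof}

\begin{lemma}\label{lem:one}
In polynomial time we can find a split of price at most $9\lambda L/\Delta$ whose cut faces have total length at most $4\Delta$.
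\end{lemma}
\begin{proof}
Take $X$ from Lemma~\ref{lem:grow}, and let $H$ be the union of the directed cycles of $G-X$.
The components of $H$ are the strong components of $G-X$ that have an arc.
The faces of $G$ inside one face of $H$ are connected in $D_0$ through partners of arcs outside $H$.
By Lemma~\ref{lem:dual}, they form a set that satisfies (S1).

Let $T$ be the incidence graph between the components of $H$ and the faces of $H$.
As for any plane graph, $T$ is a tree, and the subtrees left by removing a component $K$ correspond to the faces of $K$.
Give each face of $H$ a mass equal to the number of faces of $G$ inside it, and give the components mass zero.
Recall that every tree with masses has a \emph{centroid}, a node whose removal leaves subtrees of at most half the total mass each.

We will find a set $Y$ satisfying (S1), a set $R\subseteq V(G)$ with $\ell(R)\le4\Delta$, and an ordered partition of $V(D_0)\setminus Y$ into \emph{parts} such that
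\begin{enumerate}
\item[(i)] each part has at most $5N_0/6$ elements;
\item[(ii)] no arc of $D_0$ goes from a later part to an earlier one;
\item[(iii)] each vertex of $G$ outside $R$ is incident to faces from at most one part.
\end{enumerate}

\begin{description}
\item[Case 1: no component of $H$ is central.]
Some face of $H$ is a centroid of $T$.
Indeed, suppose a component is a centroid.
As it is not central, one of its subtrees has mass exactly $N_0/2$, and its neighbor in that subtree is also a centroid.

Let $Y$ consist of the faces of $G$ inside a centroid face.
Each subtree left by removing this face gives one part, and we order the parts arbitrarily.
Then (i) holds.
Every vertex of $G$, and the interior of every arc, lies in a single face or a single component of $H$.
So its incident faces outside $Y$ belong to one part.
This gives (ii) and (iii) with $R=\emptyset$.

\item[Case 2: $H$ has a central component $K$.]
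Put a new \emph{center} in each face of $K$ and join it by a \emph{spoke} to every corner of that face.
Each face of the resulting plane graph has three sides, and we call it a triangle.
For each face of $K$, give one of its triangles a mass equal to the number of faces of $G$ inside that face of $K$.
Give the other triangles mass zero.

Take a shortest-path out-tree of $K$ from any root $r$.
Extend it to a spanning tree by one spoke for each center.
The edges outside this tree form a spanning tree of the triangles with maximum degree at most three.
A centroid of the latter tree has mass less than $N_0/2$, because $K$ is central.
So its heaviest subtree has mass between $N_0/6$ and $N_0/2$.
Let $e$ be the edge that attaches this subtree, and let $\gamma$ be the undirected cycle that $e$ closes in the first tree.
Each side of $\gamma$ has mass at most $5N_0/6$.

Centers are leaves of the first tree, so there are two possibilities.
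Either $e$ is an arc $(x,y)$ of $K$ and $\gamma$ contains no center, or $\gamma$ contains exactly one center, whose neighbors on $\gamma$ we call $x$ and $y$.
In both cases the rest of $\gamma$ lies on the tree paths from $r$ to $x$ and to $y$.

Define a closed walk $W$ in $K$ as follows.
Go from $r$ to $x$ along the tree, take $e$ if it is an arc of $K$, and return to $r$ by a shortest path.
Then go to $y$ along the tree and return to $r$ by a shortest path.
This walk contains every vertex and arc of $K$ that lies on $\gamma$.
Let $R$ be its vertex set.
It is covered by four shortest paths of $K$, so $\ell(R)\le4\Delta$.

If $\gamma$ contains no center, let $Y=\emptyset$.
Otherwise let $\varphi$ be the face of $K$ that contains this center.
Exactly one face of $H$ inside $\varphi$ is incident to $K$, and we let $Y$ consist of the faces of $G$ inside it.
Thus every face of $G$ inside $\varphi$ that is incident to $K$ belongs to $Y$.

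Divide the faces of $G$ outside $Y$ into three \emph{classes}: those inside $\varphi$ (if it exists), the remaining ones on one side of $\gamma$, and the remaining ones on the other side.
The first class has fewer than $N_0/2$ elements.
Each face of $K$ other than $\varphi$ lies on one side of $\gamma$ together with its mass.
So the other two classes have at most $5N_0/6$ elements each.

Let $h$ be the winding number of $W$.
A part consists of the faces with a given class and a given value of $h$.
We order the parts by increasing $h$, breaking ties arbitrarily.
Then (i) holds.

Consider a vertex or an arc of $G$ that is not on $W$.
All its incident faces have the same value of $h$.
If it does not belong to $K$, these faces lie in a single face of $K$.
If it belongs to $K$, it is not on $\gamma$, so its incident faces outside $Y$ lie outside $\varphi$ and on the same side of $\gamma$.
Either way, its incident faces outside $Y$ belong to one part.
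This proves (iii).
It also shows that an arc of $D_0$ between different parts is the partner of an arc of $W$.
By Observation~\ref{obs:wind}, $h$ increases strictly along such an arc, which proves (ii).
\end{description}

Append each component of $D$ other than $D_0$ as a further part.
Each has at most $N/2$ vertices.
If the parts have at most $11N/12$ vertices in total, let $P_1$ be their union and let $P_2=\emptyset$.
Otherwise let $P_1$ be the union of the shortest initial sequence of parts with at least $N/12$ vertices, and let $P_2$ be the union of the rest.
Then $|P_1|\le N/12+5N/6=11N/12$ and $|P_2|\le 11N/12$, so (S3) holds.
Condition (S2) follows from (ii).
By (iii), every cut face lies in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\Delta=9\lambda/\delta$.
We produce $\lambda B$ splits, one at a time.
For $f\in\F$, let $k_f$ be the number of splits produced so far that cut $f$, and put
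\[
y_f=\Bigl(1+\frac1{w(f)}\Bigr)^{k_f},\qquad \Phi=\sum_{f\in\F}y_f,\qquad \ell(f)=\frac{B\,y_f}{w(f)\,\Phi}.
\]
The next split is given by Lemma~\ref{lem:one} for these lengths.
Here $L=B$, so its price is at most $\delta B$.
The lengths are rationals of polynomial size, so the time bound holds.

If the new split cuts the set $C\subseteq\F$, then $\Phi$ increases by
\[
\sum_{f\in C}\frac{y_f}{w(f)}=\frac{\ell(C)}{B}\,\Phi\le\frac{4\Delta}{B}\,\Phi.
\]
Initially $\Phi\le n$.
Since $(1+1/m)^m\ge2$ for $m\ge1$, at the end every $f\in\F$ satisfies
\[
2^{k_f/w(f)}\le y_f\le\Phi\le n\,e^{4\Delta\lambda}\le2^{(1+6\Delta)\lambda}=2^{c\lambda}.
\]
So $k_f\le c\lambda\,w(f)$.
If $w(O)\le B$, then $\sum_{f\in O}k_f\le c\lambda B$.
One of the $\lambda B$ splits therefore cuts at most $c$ faces of $O$.
\end{proof}

\end{document}
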